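\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{hp}[thm]{Hypothesis}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\kk}{\mathbf k}
\newcommand{\ee}{\mathbf e}
\newcommand{\one}{\mathbf 1}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cU}{\mathcal U}
\newcommand{\fu}{\mathfrak u}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\La}{\Lambda}
\newcommand{\Si}{\Sigma}
\newcommand{\ep}{\epsilon}
\newcommand{\bt}{\boxtimes}
\newcommand{\sHom}{R\mathcal{H}om}
\newcommand{\mhom}{\mu hom}
\DeclareMathOperator{\Vol}{Vol}
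\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Sp}{Sp}

\title{Finiteness Theorems for Minimal Lagrangians in Negative K\"ahler--Einstein Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that a compact K\"ahler--Einstein manifold of negative scalar curvature contains only finitely many closed embedded minimal Lagrangians of volume at most $V,$ and that their number is at most $\exp(CV^2).$
Nothing is assumed about their dimension, topology, curvature or Floer cohomology.
The result extends to the $J$-minimal submanifolds of Lotay and Pacini.
The proof combines the Hamiltonian perturbations used by Imagi \cite{Im} for Thomas--Yau uniqueness with a pigeonhole principle for sheaves.
\end{abstract}

\section{Introduction}
A closed hyperbolic surface has finitely many closed geodesics of bounded length.
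This paper answers the corresponding question for embedded minimal Lagrangians in higher dimensions.
The main result is the following; Corollary \ref{final} is a more general version.

\begin{thm}\label{main}
Let $X$ be a compact K\"ahler--Einstein manifold of negative scalar curvature.
Then there is a constant $C$ such that for every $V\ge1$ the number of closed connected embedded minimal Lagrangians in $X$ of volume at most $V$ is at most $\exp(CV^2).$
\end{thm}

\begin{rem}
{\bf(i)}
Closed minimal Lagrangians in such an $X$ are strictly stable and so isolated in the smooth topology; see Bryant \cite{Br} and Oh \cite{Oh}.
Lee \cite{Lee} for surfaces, and Lotay and Pacini \cite{LP} in general, prove that they persist when $X$ is deformed.
These results do not prevent a sequence of bounded volume from accumulating at a singular or multiple limit, and stability gives no curvature estimate in higher codimension.
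To our knowledge finiteness was unknown in every complex dimension $n\ge3,$ even for Lagrangians of a fixed diffeomorphism type.

{\bf(ii)}
The sign of the curvature is essential, since flat tori and $\C P^n$ contain continuous families of minimal Lagrangians.
So is the volume bound, as we see from products of simple closed geodesics in a product of hyperbolic surfaces.

{\bf(iii)}
The closest earlier result is Imagi's uniqueness theorem \cite[Theorem 1.3]{Im}, which generalizes that of Thomas and Yau \cite[Theorem 4.3]{TY}.
It concerns two minimal Lagrangians which define isomorphic objects of the Fukaya category, satisfy a Floer nonvanishing condition and have equal gradings along their intersection.
None of these hypotheses is available to us.
What we take from \cite{Im} is its key step, which goes back to Imagi, Joyce and Oliveira dos Santos \cite[Theorem 4.7]{IJO}: by the \L{}ojasiewicz inequality, a tangency between two minimal Lagrangians can be perturbed away without creating intersection points of index $0$ or $n.$
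\end{rem}

The Einstein condition may be dropped if we use the $J$-volume of totally real submanifolds, whose critical points are the $J$-minimal submanifolds \cite{LP}.

\begin{thm}\label{Jmin}
Let $X$ be a compact real analytic K\"ahler manifold with negative definite Ricci curvature.
Then there is a constant $C$ such that for every $V\ge1$ the number of closed connected embedded $J$-minimal submanifolds of $X$ of $J$-volume at most $V$ is at most $\exp(CV^2).$
\end{thm}

The following is an immediate consequence of Theorem \ref{main}.

\begin{cor}
Let $X$ be as in Theorem \ref{main}.
The volumes of the closed embedded minimal Lagrangians in $X$ form a closed discrete subset of $\R.$
Those of volume at most $V$ have finitely many diffeomorphism types, and their second fundamental forms are bounded in terms of $X$ and $V.$
\end{cor}

The proof makes no analysis of singular limits.
A minimal Lagrangian lifts to a Legendrian in a circle bundle over $X.$
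We thicken this to a Legendrian in a fixed jet space, which carries a sheaf of $\mathbb F_2$-vector spaces.
The volume controls the stalks, so that up to an error $\ep$ there are at most $\exp(CV^2)$ such sheaves.
If two of them are $\ep$-close, there must be a Reeb chord of nonpositive length and nonpositive index between the two Legendrians.
In negative curvature such a chord can only be a tangency, and the perturbation removes it.

The sheaf theory we use is due to Kashiwara and Schapira \cite{KS}, Tamarkin \cite{Ta}, Guillermou, Kashiwara and Schapira \cite{GKS}, Guillermou \cite{Gu} and Ike \cite{Ike}.
The idea of embedding in high codimension, thickening and doubling is that of Nadler and Shende \cite{NS}; our embedding is in the manner of Gotay and Tuynman \cite{GT}.
The approximation of sheaves by piecewise linear ones appears in \cite{KS2}, and bounds for barcodes by volume in \c Cineli, Ginzburg and G\"urel \cite{CGG}.
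Related compactness and approximation results for Lagrangians are due to Chass\'e \cite{Ch}, under curvature bounds, and to Ambrosioni, Biran and Cornea \cite{ABC}.

In \S\ref{s2} we relate the index of a chord to its length.
In \S\ref{s3} we construct the thickening.
In \S\ref{s4} we recall what we need about sheaves and prove a lifting lemma and a compactness theorem.
In \S\ref{s5} we make the perturbations.
In \S\ref{s6} we combine these to prove the results above.

We do not claim that the bound $\exp(CV^2)$ is sharp; for $n=1$ the growth is polynomial by Mirzakhani \cite{Mi}.
Immersed Lagrangians are covered only under the angle condition of Corollary \ref{final}.

\section{Gradings and Gauss Lifts}\label{s2}
We use a Maslov index which does not require transversality.

\begin{dfn}
A {\it grading} of a Lagrangian plane $\ell\subset\C^d$ is a number $\phi\in\R$ such that the determinant of a real basis of $\ell$ lies in $e^{i\phi}\R.$
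Let $(\ell,\phi)$ and $(\ell',\phi')$ be graded planes.
A unitary transformation takes $\ell$ to $\R^d$ and $\ell'$ to $e^{i\theta_1}\R\oplus\dots\oplus e^{i\theta_d}\R$ with $\theta_j\in[0,\pi).$
We call the $\theta_j$ the {\it angles} from $\ell$ to $\ell'$ and put
\[\mu(\ell,\ell'):=\frac1\pi(\theta_1+\dots+\theta_d+\phi-\phi')\in\Z.\]
\end{dfn}

This index is additive under direct sums and lower semicontinuous.
It is constant in continuous families along which $\dim(\ell\cap\ell')$ is constant, and hence invariant under the universal cover of $\Sp(2d,\R).$
For a real symmetric matrix $A$ we give $\ell_A:=\{v+iAv:v\in\R^d\}$ the {\it standard grading} $\tr\arctan A.$
Shearing $\ell_A$ to $\ell_0$ we find
\begin{equation}\label{morse}
\mu(\ell_A,\ell_{A'})=\text{the number of negative eigenvalues of }A'-A.
\end{equation}

We give $J^1\R^d=T^*\R^d\times\R$ coordinates $(q,p,t)$ and the contact form $dt+p\,dq,$ and identify its contact planes with $\C^d$ by $q-ip.$
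A grading of a Legendrian is a continuous grading of its tangent planes.
The Legendrian {\it of height} $b$ is $\{t=b(q),\ p=-db(q)\};$ its tangent planes are $\ell_{D^2b}.$
The {\it speed} of a Legendrian isotopy is the value of the contact form on its velocity.

We work under the following:

\begin{hp}\label{hyp}
$(X,\omega,J)$ is a real analytic K\"ahler manifold of complex dimension $n.$
Denote by $P\to X$ the circle bundle of real lines in the complex line bundle $\det TX,$ and by $R_a:P\to P$ multiplication by $e^{ia},$ which has period $\pi.$
There is given a real analytic connection form $\alpha$ on $P,$ equal to $1$ on the generator of $R_a,$ with $d\alpha=\omega.$
We fix a relatively compact open set $X_0\subset X$ and a number $\delta\in(0,1].$
\end{hp}

Thus $\alpha$ is a contact form with Reeb flow $R_a.$
A totally real immersed $n$-manifold $L$ in $X$ has the {\it Gauss lift} $L\to P,$ $x\mapsto\det T_xL.$
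We call $L$ {\it Maslov-zero} if its Gauss lift is Legendrian.
It is then Lagrangian for $\omega.$

\begin{exam}\label{ex}
Let $g$ be a real analytic K\"ahler metric whose Ricci form $\rho$ is negative definite.
Its Levi-Civita connection induces a connection form $\alpha$ on $P$ with $d\alpha=-\rho,$ so we may take $\omega=-\rho.$
A totally real submanifold is Maslov-zero if and only if it is $J$-minimal \cite[Theorem 2.4]{LP}.
Its $J$-volume density is the restriction of the $g$-norm on $\det TX.$
On an $\omega$-Lagrangian in $X_0$ this is uniformly comparable to the volume density of the metric of $\omega.$

A K\"ahler--Einstein metric is real analytic in holomorphic coordinates.
If it has negative scalar curvature, $\omega$ is a constant multiple of its K\"ahler form, and the Maslov-zero submanifolds are exactly the minimal Lagrangians \cite{Br,LP}.
\end{exam}

We shall have to perturb Gauss lifts, so we introduce a larger class.
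If $\La\subset P$ is Legendrian and $x\in\La,$ we denote by $\ell_x\subset TX$ the projection of $T_x\La,$ which is a Lagrangian plane.
We measure $\Vol\La$ with the metric pulled back from $(X,\omega,J).$

\begin{dfn}
A closed connected embedded Legendrian $\La\subset P$ over $X_0$ is {\it admissible} if $R_a\La\cap\La=\emptyset$ for $0<|a|\le\delta,$ and there is a continuous function $\beta:\La\to(-1,1)$ with $\det\ell_x=R_{\beta(x)}x.$
We call $\beta$ the {\it defect.}

Let $\La,\La'$ be admissible, with defects $\beta,\beta'.$
A {\it chord} from $\La$ to $\La'$ of {\it length} $a\in\R$ is a point $x\in\La$ with $x':=R_ax\in\La'.$
Its {\it index} is the integer
\begin{equation}\label{index}
\frac1\pi\bigl(\theta_1+\dots+\theta_n+\beta(x)-\beta'(x')-a\bigr)
\end{equation}
where the $\theta_j$ are the angles from $\ell_x$ to $\ell'_{x'}.$
The ordered pair $(\La,\La')$ is {\it transverse} if these two planes are transverse at every chord.
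It is {\it positive} if every chord of length in $[-1,0]$ has index at least $1.$
\end{dfn}

Admissibility is a $C^1$-open condition on Legendrians.
So is positivity, by compactness and the lower semicontinuity of the index.
The Gauss lift of a closed connected embedded Maslov-zero Lagrangian in $X_0$ is admissible, with zero defect.
The sign of the curvature is used through the sign of $a$ in \eqref{index}, which gives at once:

\begin{lem}\label{tangent}
Let $\La,\La'$ have zero defect.
Then a chord from $\La$ to $\La'$ of nonpositive length and nonpositive index has length $0,$ and $\La,\La'$ have the same tangent space there.\qed
\end{lem}

\section{Legendrian Products}\label{s3}
Let $Y\to X$ be the unitary frame bundle of $(X,\omega,J),$ and $Y_0$ its part over $X_0.$
The determinant defines a fibration $Y\to P$ with compact fibres, by which we pull back $\alpha.$
We lift $R_a$ to $Y$ as multiplication by $e^{ia/n}.$
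Choose a principal connection $A$ on $Y$ with $-i\tr A=\alpha.$
The solder form and $A$ identify every tangent space of $Y$ with
\[\C^n\oplus\fu(n)=\C^n\oplus\su(n)\oplus\R.\]
Here $\alpha$ is the last coordinate and $d\alpha$ is the standard symplectic form of $\C^n.$
We identify $\su(n)$ with $\R^{n^2-1}.$

We write $(v,w,z)$ for the coordinates on an auxiliary space $J^1\R^m,$ and put $\ee:=(1,0,\dots,0)\in\R^m.$
We denote by $T_c$ both the translation $v\mapsto v+c\ee$ and, on $J^1\R^N,$ the translation $t\mapsto t+c.$

\begin{lem}\label{embed}
There exist $m\ge2,$ a ball $\cO\subset T^*\R^m$ centred at $(0,\ee),$ on which $w_1>0,$ and an embedding $\Phi:Y_0\times\cO\to J^1\R^N,$ $N=n+(n^2-1)+m,$ with the following properties.
\begin{itemize}
\item[\bf(i)] $\Phi^*(dt+p\,dq)=(\alpha+w\,dv)/w_1,$ and $\Phi$ commutes with $T_c.$
\item[\bf(ii)] Along $\Phi$ the contact distribution has a trivialization by $\C^n\oplus\C^{n^2-1}\oplus\C^m,$ symplectic up to a positive factor, in which $d\Phi$ maps a vector $(\xi_1,\xi_2,\xi_3;\dot v,\dot w)\in\ker(\alpha+w\,dv)$ to $(\xi_1,\xi_2,\dot v-i\dot w).$
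\item[\bf(iii)] The transition map $Y_0\times\cO\to\Sp(2N,\R)\times\R_{>0}$ from this trivialization to the standard one lifts to the universal cover.
\end{itemize}
All these data extend to a neighbourhood of the closure of $Y_0\times\cO.$
\end{lem}

\begin{proof}
Since $Y$ is parallelizable, $Y\times\R^l$ is diffeomorphic to an open subset of $\R^N$ for $l$ large, where $N=2n+n^2+l.$
Put $m:=n+l+1.$
The tangent bundle of $Y\times\R^l$ is trivialized by $E:=\C^n\oplus\fu(n)\oplus\R^l.$
Let $\iota:Y\to T^*\R^N$ be the restriction to $Y\times\{0\}$ of the graph of $\alpha,$ so that $\iota^*(p\,dq)=\alpha.$
Along $\iota$ the tangent space of $T^*\R^N$ is the sum $E\oplus E^*$ of the tangent spaces to the graph and to the cotangent fibre.
The symplectic form on $E\oplus E^*$ is the canonical one plus $d\alpha,$ so it does not depend on the point of $Y.$

Consider also $Y\times\fu(n)^*\times T^*\R^{m-1},$ with points $(y,\eta,q',p')$ and the $1$-form $\lambda:=\alpha+\langle\eta,A\rangle+p'dq'.$
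Along $Y$ the form $d\lambda$ is the standard symplectic form on $\C^n\oplus\fu(n)\oplus\fu(n)^*\oplus\C^{m-1}.$
By Witt's theorem there is a linear symplectic isomorphism from this space to $E\oplus E^*$ which is the identity on $\C^n\oplus\fu(n).$
By the Darboux--Weinstein theorem \cite{We}, $\iota$ extends to a symplectomorphism $\Psi$ between neighbourhoods of $Y$ whose derivative at every point of $Y$ is this one isomorphism.
The closed form $\Psi^*(p\,dq)-\lambda$ restricts to zero on $Y,$ so on a tubular neighbourhood it is the differential of a function $G.$
For $(v,w)$ near $(0,\ee)$ put
\[\eta=(w_1^{-1}-1)(-i\tr),\qquad q'=(v_2,\dots,v_m),\qquad p'=(w_2,\dots,w_m)/w_1,\]
and define $\Phi(y,v,w):=\bigl(\Psi(y,\eta,q',p'),\,v_1-G(y,\eta,q',p')\bigr).$
Then (i) holds.

By (i) the images of $\C^n$ and $\C^m$ span a symplectic subbundle of the contact distribution, and the image of $\su(n)$ is Lagrangian in its symplectic orthogonal.
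A Lagrangian complement to it in this orthogonal determines a trivialization as in (ii).
Complements form a contractible space, so we may choose one which along $Y\times\{(0,\ee)\}$ is the annihilator in $\fu(n)^*$ of the centre of $\fu(n).$
There the tangent space $E^*$ to the cotangent fibre is a constant Lagrangian plane in both trivializations.
So the transition map has Maslov index zero on every loop, which proves (iii).
\end{proof}

Fix a lift as in (iii).
By a {\it model} we mean a closed embedded graded Legendrian $W\subset\cO\times(-\delta/2,\delta/2)\subset J^1\R^m,$ possibly disconnected.
For an admissible $\La,$ with preimage $Y_\La\subset Y,$ we put
\[\La\bt W:=\{\Phi(R_zy,v,w):y\in Y_\La,\ (v,w,z)\in W\}.\]
This is a closed Legendrian in $J^1\R^N$ by (i), and it is embedded because $R_a\La\cap\La=\emptyset$ for $0<|a|\le\delta.$
In the trivialization (ii) its tangent plane is the direct sum of three planes: $\ell_x$ read in the frame $R_zy,$ where $x\in\La$ is the image of $y;$ the plane $\R^{n^2-1};$ and $TW.$
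We grade these by $\beta(x)-z,$ by $0$ and by the grading of $W.$
The lift in (iii) then gives a grading of $\La\bt W.$

\begin{lem}\label{product}
{\bf(i)} For each model $W$ there is $C_W$ such that, for every admissible $\La,$ the grading of $\La\bt W$ is bounded by $C_W$ and $\Vol(\La\bt W)\le C_W\Vol\La.$

{\bf(ii)} The set $(\La\bt W)\cap(\La'\bt W')$ consists of one copy of the fibre of $Y\to P$ for each triple formed by points $(v,w,z)\in W$ and $(v,w,z')\in W'$ and a chord from $\La$ to $\La'$ of length $z-z'.$
There the index $\mu$ of the two tangent planes is the index of the chord plus $\mu(TW,TW').$
The intersection is clean there if $(\La,\La')$ is transverse and $TW,TW'\subset\C^m$ are transverse.
\end{lem}

\begin{proof}
The volume of $Y_\La$ is a constant multiple of $\Vol\La,$ and $d\Phi$ and the lifted transition map are bounded.
This proves (i).
For (ii), the equation $R_zy=R_{z'}y'$ implies $x'=R_{z-z'}x.$
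The gradings of the first summands then differ by $\beta(x)-\beta'(x')-(z-z'),$ as in \eqref{index}, and the second summands contribute $0.$
Under the transversality assumptions the tangent planes meet in $\R^{n^2-1},$ which is the tangent space to the fibre.
\end{proof}

We now choose one model, independently of $\La.$
Take a Whitney sphere in $T^*\R^m$ and a point on it other than the double point.
After an affine symplectic transformation this point is $(0,\ee)$ and the sphere is tangent there to the plane $\{w=\ee\}.$
After a $C^1$-small Hamiltonian perturbation it agrees with that plane near $(0,\ee).$
Shrink it about this point and let $W_0\subset\cO\times(-\delta/2,\delta/2)$ be its Legendrian lift through $(0,\ee,0).$
It is embedded, and over a neighbourhood of $(0,\ee)$ it is the single sheet of height $-v_1.$
As $W_0$ is simply connected, it has a grading which vanishes on this sheet.

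Let $W_0^+$ be the positive push-off of $W_0$ given, in a standard neighbourhood of $W_0,$ by a small positive function whose differential at $(0,\ee,0)$ is nonzero.
Its projection to $\cO$ misses $(0,\ee).$
From now on $W:=W_0\cup W_0^+.$
The grading of $W_0^+$ will be specified in \S\ref{s6}.

Choose a smooth function $\chi:\R^m\to[0,1]$ with small support, whose only critical point in $\{\chi>0\}$ is a nondegenerate maximum $\chi(0)=1.$
There are then a neighbourhood $\cO'$ of $(0,\ee)$ and a number $c_*\in(0,1)$ such that for $c,s\in[0,c_*]$ the following defines a model $W^{c,s}$:
\begin{equation}\label{bump}
\begin{split}
&\text{over $\cO'$ it is the single sheet of height $-v_1+c+s\chi(v),$}\\
&\text{and elsewhere it is $T_cW.$}
\end{split}
\end{equation}
We have $W^{c,0}=T_cW.$
We grade $W^{c,s}$ by continuity, so that this sheet has the standard grading.
Since $w_1>0,$ the field $\partial/\partial v_1$ is nowhere tangent to $W.$
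So after decreasing $c_*$ we have
\begin{equation}\label{displace}
W\cap T_cW=\emptyset\quad\text{for }0<c\le c_*.
\end{equation}
The isotopy $s\mapsto\La\bt W^{c,s}$ has speed $\chi/w_1$ on the part coming from the sheet in \eqref{bump}, and is stationary where this is not positive and on all other parts.

\section{Lifting and Compactness Theorems for Sheaves}\label{s4}
Put $\kk:=\mathbb F_2$ and $M:=\R^N\times\R.$
We identify $(q,p,t)\in J^1\R^N$ with the ray through the covector $dt+p\,dq,$ and denote the union of these rays by $T^+M\subset T^*M.$
Let $\Si\subset J^1\R^N$ be a closed embedded Legendrian.
By a {\it sheaf on} $\Si$ we mean a compactly supported object $F$ of the bounded derived category $D^b(\kk_M)$ whose microsupport, away from the zero section, is the cone over $\Si,$ and which is simple along this cone \cite[Definition 7.5.4]{KS}.
We use the following known results.

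\begin{thm}\label{known}
{\bf(i)} A sheaf $F$ on $\Si$ induces a grading of $\Si.$
Where $\Si$ is of height $b,$ it is microlocally isomorphic to some $\kk_{\{t\ge b\}}[d],$ and the grading is $\tr\arctan D^2b+\pi d.$
If $F'$ is a sheaf on $\Si'$ and $\Si,\Si'$ meet cleanly, then $\mhom(F,F')|_{T^+M}$ is supported on the cone over $\Si\cap\Si',$ and on each component it is the constant sheaf in degree $\mu(T\Si,T\Si').$

{\bf(ii)} Let $(\Si_s)_{s\in I}$ be a Legendrian isotopy.
A sheaf $F_0$ on $\Si_0$ extends to an object $F_I$ on $M\times I,$ microsupported on the Legendrian trace of the isotopy, whose slices $F_s$ are sheaves on $\Si_s.$
Their gradings vary continuously.
If the speed is nonnegative, there are continuation morphisms $F_s\to F_{s'}$ for $s\le s',$ compatible with composition.
Up to shift, the cone of this morphism is the direct image on $M$ of $(F_I)_{M\times[s,s')}.$

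{\bf(iii)} Let $\Si$ be graded and let $\Si^+$ be a sufficiently small positive push-off.
Then there is a sheaf on $\Si\cup\Si^+$ which induces the given grading on $\Si,$ and on $\Si^+$ the transported grading shifted by a universal constant.
\end{thm}

Part (i) follows from \cite[Theorem 7.2.1, Proposition 7.5.6 and Theorem 7.5.11]{KS}; see \cite[\S4 and Appendix C]{Ike}.
To check the convention, note that for heights $b,b'$ the stalk of $\mhom(\kk_{\{t\ge b\}},\kk_{\{t\ge b'\}})$ is the cohomology of a small ball relative to $\{b'<b\},$ in agreement with \eqref{morse}.
Part (ii) is \cite[Theorem 3.7, Propositions 3.12 and 4.8]{GKS}.
Part (iii) is Guillermou's doubling construction \cite[Parts 10--12]{Gu}, in which the Maslov class is the only obstruction over $\mathbb F_2;$ see also \cite[Theorem 4.1]{KL}.
The doubled sheaf is locally the cone of a morphism from a sheaf to its translate, which accounts for the shift.

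For the rest of this section all Legendrians lie in a fixed bounded set $\cU\subset J^1\R^N.$
Choose a basis of $M$ with sum $\partial/\partial t,$ consisting of vectors close to $(N+1)^{-1}\partial/\partial t.$
In the resulting coordinates $\partial/\partial t=\one:=(1,\dots,1),$ and the covectors of $\cU$ have positive components.
Order $M$ componentwise, put $\gamma:=(-\infty,0]^{N+1},$ and let $M_\gamma$ be $M$ with the topology of those open sets $U$ for which $U+\gamma=U.$
By \cite[\S3.5 and Proposition 5.2.3]{KS} and \cite[Theorem 1.5]{KS2}, inverse image under $M\to M_\gamma$ identifies $D^b(\kk_{M_\gamma})$ with the full subcategory $\cD\subset D^b(\kk_M)$ of objects microsupported in $M\times[0,\infty)^{N+1}.$
Moreover
\begin{equation}\label{convex}
R\Gamma(U+\gamma;F)\cong R\Gamma(U;F)\quad\text{for $F\in\cD$ and $U$ convex and open.}
\end{equation}
So a continuous map $u:M_\gamma\to M_\gamma$ acts on $\cD$ by $u^{-1},$ with $(u^{-1}F)_x=F_{u(x)}.$
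If $u\ge u',$ every neighbourhood of $u(x)$ in $M_\gamma$ contains $u'(x).$
This gives natural transformations $u^{-1}\to u'^{-1},$ compatible with compositions.
The maps $x\mapsto x-c\one$ give the translations $T_c$ and Tamarkin's morphisms $T_aF\to T_bF$ for $a\le b,$ which we denote by $\tau.$

The next lemma is proved as in Ike \cite[\S4]{Ike}.

\begin{lem}\label{translate}
Let $F,F'$ be sheaves on $\Si,\Si',$ let $a<b,$ and consider
\[\tau:\RHom(F,T_aF')\to\RHom(F,T_bF').\]
If $\Si\cap T_c\Si'=\emptyset$ for all $c\in(a,b],$ this is an isomorphism.
If $\Si$ meets $T_c\Si'$ for just one $c\in(a,b],$ its cone is $R\Gamma(T^+M;\mhom(F,T_cF')).$
\end{lem}

\begin{proof}
Let $\pi_M,\pi_\R$ be the projections of $M\times\R$ and put $\sigma(x,c):=x-c\one.$
Define
\[\cH:=R\pi_{\R*}\sHom(\pi_M^{-1}F,\sigma^{-1}F').\]
The natural morphism $T_aF'\to R\pi_{M*}(\sigma^{-1}F'|_{\{c>a\}})$ is an isomorphism, since by \eqref{convex} the sections of both sides over a convex open set $U$ are $R\Gamma(U-a\one+\gamma;F').$
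So $\RHom(F,T_aF')\cong R\Gamma((a,\infty);\cH),$ and $\tau$ is the restriction map.
By \cite[Propositions 5.4.4 and 5.4.14]{KS}, $\cH$ is locally constant near every $c$ with $\Si\cap T_c\Si'=\emptyset.$
This proves the first assertion.

For the second we may suppose $c=0.$
The cone is then $(R\Gamma_{(-\infty,0]}\cH)_0[1].$
The map $(\sigma,\pi_M):M\times\R\to M\times M$ is non-characteristic for the kernel which defines $\mhom(F,F'),$ because nonzero covectors in both microsupports are positive on $\one.$
The preimage of the diagonal is $M\times\{0\},$ which maps onto it diffeomorphically.
So the inverse and direct image formulae for microlocalization \cite[Corollary 6.7.3 and Proposition 4.3.4]{KS} identify the cone with $R\Gamma(T^+M;\mhom(F,F')).$
\end{proof}

We deduce that morphisms can be lifted across intersections of positive index.

\begin{lem}\label{lift}
Let $(\Si_s)_{0\le s\le s_1}$ be a Legendrian isotopy of nonnegative speed, $F_s$ sheaves on it as in Theorem \ref{known} {\rm(ii)}, and $F'$ a sheaf on $\Si'.$
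Suppose that $\Si_s$ meets $\Si'$ for only finitely many $s,$ all in $(0,s_1).$
Suppose that these intersections are clean, and that at their points the speed is positive and $\mu(T\Si_s,T\Si')\ge1.$
Then every morphism $F_0\to F'$ factors through the continuation morphism $F_0\to F_{s_1}.$
\end{lem}

\begin{proof}
First let $\Si_s$ be disjoint from $\Si'$ for all $s\in[s',s''].$
The direct image on $I$ of $\sHom(F_I,\pi_M^!F')$ is then locally constant near $[s',s''],$ by the same microsupport estimates as above.
So its cohomology with supports in $[s',s'')$ vanishes, and $\RHom(F_{s''},F')\to\RHom(F_{s'},F')$ is an isomorphism.

It remains to cross a time $s_0$ at which there is an intersection.
Let $x\in\Si_s\cap T_c\Si'$ with $r:=|s-s_0|+|c|$ small and nonzero.
Follow the isotopy from $x$ to a point of $\Si_{s_0},$ and the translation from $x$ to a point of $\Si'.$
By cleanness these two points can be joined, inside $\Si_{s_0}$ and $\Si'$ respectively, to one point of $\Si_{s_0}\cap\Si'$ by paths of length $O(r).$
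The integral of the contact form round the resulting loop is $O(r^2)$ by Stokes' theorem.
It also equals $\pm(\kappa(s-s_0)-c),$ where the mean speed $\kappa$ lies between two positive constants.
Hence $c(s-s_0)>0.$

Put $H(s,c):=\Hom(F_s,T_cF').$
For small $\eta>0$ we have maps
\begin{multline*}
H(s_0+\eta,0)\leftarrow H(s_0+\eta,-\eta)\to H(s_0,-\eta)\\
\to H(s_0,\eta)\to H(s_0-\eta,\eta)\leftarrow H(s_0-\eta,0).
\end{multline*}
No intersection occurs along the segments corresponding to the four outer maps, so these are isomorphisms.
By Lemma \ref{translate} and Theorem \ref{known} (i) the cone corresponding to the middle map has cohomology only in degrees $\ge1,$ so that map is onto.
Composition on the left commutes with composition on the right.
Therefore $H(s_0+\eta,0)\to H(s_0-\eta,0)$ is onto.
\end{proof}

We turn to the compactness theorem, in which the finiteness of $\kk$ is used.

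\begin{thm}\label{compact}
Given $\cU$ and $B,\ep_0>0$ there is $C$ with the following property.
Let $V\ge1$ and take a family of more than $\exp(CV^2)$ sheaves on Legendrians in $\cU$ of volume at most $V,$ whose gradings are bounded by $B.$
Then the family has two members $F,F'$ such that, for every $\ep\ge\ep_0,$ the morphism $\tau:F\to T_{2\ep}F$ factors through $T_\ep F'.$
\end{thm}

\begin{proof}
Constants will depend only on $\cU,B,\ep_0.$
Let $F$ be a member of the family, on $\Si.$
It is locally constant off the front of $\Si$ and has compact support, so it vanishes outside a fixed cube.
Almost every $q\in\R^N$ is a regular value of $\Si\to\R^N,$ with $\nu(q)$ preimages say.
For almost every $q$ these have distinct $t$-coordinates, because two sheets have different slopes wherever their heights agree.
Along $\{q\}\times\R$ the stalk of $F$ then changes $\nu(q)$ times, each time by a one-dimensional cone.
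Its degree is bounded, by Theorem \ref{known} (i).
So for almost every $x=(q,t)$ the cohomology of $F_x$ lies in a fixed range of degrees and has total dimension at most $\nu(q).$
By the area formula,
\[\int_M\dim H^*(F_x)\,dx\le C_1V.\]
Put $h:=\ep_0/2.$
By averaging there is $x_0\in[0,h)^{N+1},$ depending on $F,$ such that the stalks at the points of $x_0+h\Z^{N+1}$ lie in that range of degrees and have dimensions adding up to at most $C_2V.$

Put $u(x):=h\lfloor x/h\rfloor+x_0,$ with integer parts taken componentwise.
This map is increasing and upper semicontinuous, hence continuous on $M_\gamma.$
Put $G:=u^{-1}F\in\cD.$
Since $x+h\one\ge u(x)\ge x-h\one,$ we have morphisms $F\to T_hG$ and $G\to T_hF,$ and both composites $F\to T_{2h}F$ and $G\to T_{2h}G$ are $\tau.$

We count the possible $G.$
It vanishes outside a fixed box made up of half-open cubes $Q_1,\dots,Q_r$ of the form $y+[0,h)^{N+1},$ $y\in h\Z^{N+1}.$
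On $Q_i$ the map $u$ is constant, so $G$ is the constant complex with some stalk $E_i.$
The dimensions $d_i:=\dim H^*(E_i)$ satisfy $\sum d_i\le C_2V.$
Number the cubes compatibly with the order of $M,$ so that $Q_1\cup\dots\cup Q_i$ is open in the box.
Let $G_i$ be the restriction of $G$ to this union, extended by zero.
There are distinguished triangles
\[G_{i-1}\to G_i\to\kk_{Q_i}\otimes E_i\to G_{i-1}[1].\]
The last arrow determines $G_i$ up to isomorphism.
The groups $\operatorname{Ext}^*(\kk_{Q_i},\kk_{Q_j})$ are finite-dimensional, so this arrow lies in an $\mathbb F_2$-vector space of dimension at most $C_3d_i\sum_{j<i}d_j.$
The number of choices for the graded spaces $H^*(E_i)$ is polynomial in $V.$
Hence there are at most $\exp(CV^2)$ isomorphism classes of $G.$

So two members $F,F'$ have $G\cong G'.$
By naturality of $\tau$ the composite
\[F\to T_hG\cong T_hG'\to T_{2h}F'\to T_{3h}G'\cong T_{3h}G\to T_{4h}F\]
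is $\tau.$
This proves the assertion for $\ep=\ep_0,$ and composing with $\tau$ gives it for larger $\ep.$
\end{proof}

\section{Simultaneous Perturbation Theorem}\label{s5}
This is the only section in which real analyticity is used.
Step 2 below is the argument of \cite[Theorem 5.1]{Im}, put into Legendrian form.

\begin{thm}\label{perturb}
Let $\La_1,\dots,\La_k$ be distinct admissible Legendrians with zero defect.
Then they have arbitrarily $C^\infty$-small Legendrian perturbations $\La_1',\dots,\La_k'$ such that $(\La_i',\La_j')$ is transverse and positive whenever $i\ne j.$
\end{thm}

We first write down the equation.
Near a point of $P$ take analytic coordinates $(q,p,t)$ with $\alpha=dt+p\,dq,$ such that $q-ip$ is unitary at the origin.
For a function $b$ with small $2$-jet, the defect of the Legendrian of height $b$ is an analytic function $\mathcal E(q,b,db,D^2b),$ and
\begin{equation}\label{symbol}
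\mathcal E(0,0,0,A)=\mathcal E(0,0,0,0)+\tr\arctan A.
\end{equation}
So the equation $\mathcal E=0$ is elliptic, and Legendrians with zero defect are real analytic \cite{Mo}.

We also recall the \L{}ojasiewicz inequality \cite{Lo}.
If $f$ is analytic near $0\in\R^n$ and $f(0)=0,$ then $|f|^\vartheta\le C|df|$ near $0$ for some $\vartheta\in(0,1).$
In particular
\begin{equation}\label{loj}
|f|=o(|df|)\quad\text{as }q\to0,
\end{equation}
meaning that for each $\eta>0$ we have $|f|\le\eta|df|$ near $0.$

\begin{proof}[Step 1: choice of the perturbation]
We first perturb only $\La:=\La_1.$
For $j>1$ the set $\La\cap\La_j$ is a proper analytic subset of the connected manifold $\La.$
So their union is closed and nowhere dense, and there is a Morse function $f$ on $\La$ with no critical point on it.
Let $\La^s$ be a Legendrian isotopy with $\La^0=\La$ and initial speed $f.$
We claim that $(\La^s,\La_j)$ and $(\La_j,\La^s)$ are positive for all $j>1$ and all small $s>0.$

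Otherwise, for some $j$ and one of the two orders, there are a sequence $s\to0$ and corresponding chords with lengths in $[-1,0]$ and indices $\le0.$
A subsequence converges to a chord between $\La$ and $\La_j,$ whose index is $\le0$ by lower semicontinuity.
By Lemma \ref{tangent} this is a point $x_0\in\La\cap\La_j$ of tangency, and the lengths tend to $0.$
\renewcommand{\qedsymbol}{}
\end{proof}

\begin{proof}[Step 2: estimates at the tangency]
Take coordinates as above, centred at $x_0,$ in which $\La$ is of height $0.$
Then $\La_j$ is of analytic height $u,$ and $u,du,D^2u$ vanish at $0.$
Applying \eqref{loj} to $u$ and to its first derivatives gives
\begin{equation}\label{small}
|u|+|du|=o(|D^2u|).
\end{equation}
Both $0$ and $u$ solve $\mathcal E=0.$
So by \eqref{symbol} we have $\Delta u=O(|u|+|du|)+o(|D^2u|),$ and hence
\begin{equation}\label{trace}
\Delta u=o(|D^2u|).
\end{equation}
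Near $x_0$ the Legendrian $\La^s$ is of height $f_s=sf+O(s^2),$ with the error measured in $C^2.$
As $df(0)\ne0,$ we have $df_s\ne0$ and $|D^2f_s|\le C|df_s|$ on a fixed neighbourhood of $0,$ for all small $s>0.$

The Reeb flow is translation in $t.$
So our chords lie over points $q\to0$ at which $du=df_s.$
At these points \eqref{small} shows that $D^2u\ne0$ and
\[|D^2f_s|\le C|du|=o(|D^2u|).\]
By \eqref{trace} the matrix $S:=D^2(u-f_s)$ is therefore nonzero, with $|\tr S|=o(|S|).$
A semidefinite matrix satisfies $|\tr S|\ge|S|,$ so $S$ eventually has eigenvalues of both signs.

The lengths and defects tend to $0$ and the coordinate frame tends to a unitary one.
So by \eqref{morse} and the invariance of $\mu,$ the index of the chord is the number of negative eigenvalues of $S$ or of $-S,$ according to the order.
Either is at least $1.$
This contradiction proves the claim.
\renewcommand{\qedsymbol}{}
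\end{proof}

\begin{proof}[Step 3: completion of the proof]
Replace $\La_1$ by $\La^s.$
Next apply the claim to $\La_2$ and the unperturbed $\La_3,\dots,\La_k.$
Positivity is open, so if this perturbation is small enough it is preserved for the pairs already treated.
Continuing in this way we make all ordered pairs positive.
Finally a sufficiently small generic perturbation makes them transverse as well.
\end{proof}

\section{Conclusions}\label{s6}
We first combine \S\ref{s3} and \S\ref{s4} to obtain a statement in which minimality does not appear.

\begin{thm}\label{packing}
Under Hypothesis \ref{hyp} there is $C$ with the following property.
Let $V\ge1,$ and let $\La_1,\dots,\La_k$ be admissible Legendrians of volume at most $V$ such that $(\La_i,\La_j)$ is transverse and positive whenever $i\ne j.$
Then $k\le\exp(CV^2).$
\end{thm}

\begin{proof}[Step 1: finding two close sheaves]
Moving $W_0^+$ towards $W_0$ gives an isotopy of embedded Legendrians from $\La_i\bt W$ to the union of $\La_i\bt W_0$ and an arbitrarily small positive push-off.
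So by Theorem \ref{known} (ii) and (iii) there is a sheaf on $\La_i\bt W.$
It induces the grading of \S\ref{s3}, if we give $W_0^+$ the transported grading shifted by the universal constant.

Put $\ep_0:=c_*/8$ and $\cU:=\Phi(Y_0\times\cO).$
By Lemma \ref{product} (i) and Theorem \ref{compact} there is $C$ such that, if $k>\exp(CV^2),$ two of our sheaves $F,F'$ satisfy the conclusion of that theorem.
We shall derive a contradiction.
Write $\Si=\La\bt W$ and $\Si'=\La'\bt W$ for their Legendrians.

The numbers $c$ with $\Si\cap T_c\Si'\ne\emptyset$ are critical values of differences of local generating functions, so they form a null set.
Choose $\ep\in[\ep_0,2\ep_0]$ with
\begin{equation}\label{generic}
\Si\cap T_\ep\Si'=\Si'\cap T_\ep\Si=\emptyset,
\end{equation}
and morphisms $f:F\to T_\ep F'$ and $g:T_\ep F'\to T_{2\ep}F$ with $g\circ f=\tau.$
By transversality there are finitely many chords of bounded length between $\La$ and $\La'.$
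Choose $a_0\in(0,\ep)$ such that, in either order, none has length in $(0,a_0].$
Since $3\ep<1,$ positivity gives:
\begin{equation}\label{gap}
\text{in either order, every chord of length in $[-3\ep,a_0]$ has index $\ge1.$}
\end{equation}
Put $s_1:=\ep+a_0$ and $s_2:=2\ep+2a_0,$ both at most $c_*.$
\renewcommand{\qedsymbol}{}
\end{proof}

\begin{proof}[Step 2: lifting the two morphisms]
We apply Lemma \ref{lift} to the isotopy $\La'\bt W^{\ep,s},$ $0\le s\le s_1,$ which starts at $T_\ep\Si',$ and to the fixed Legendrian $T_{2\ep}\Si=\La\bt W^{2\ep,0}.$
By \eqref{generic} there is no intersection at $s=0$ or at a stationary point.
So by Lemma \ref{product} (ii) and \eqref{bump} every intersection comes from the two sheets of heights
\[-v_1+\ep+s\chi\quad\text{and}\quad-v_1+2\ep,\]
at a point where $s>0,$ $\chi>0$ and $d\chi=0.$
Thus $v=0,$ and there is a chord from $\La'$ to $\La$ of length $s-\ep\in[-\ep,a_0].$
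This happens for finitely many $s,$ and not for $s=s_1.$
The speed there is positive.
The intersection is clean because $D^2\chi(0)$ is nondegenerate.
The index of the chord is at least $1$ by \eqref{gap}, and the models contribute a nonnegative number by \eqref{morse}.
So the lemma applies, and $g$ factors as
\[T_\ep F'\xrightarrow{\ \kappa'\ }F_1'\xrightarrow{\ g_1\ }T_{2\ep}F\]
with $F_1'$ a sheaf on $\La'\bt W^{\ep,s_1}.$

Next we apply the lemma to the isotopy $\La\bt W^{0,s},$ $0\le s\le s_2,$ and the fixed Legendrian $\La'\bt W^{\ep,s_1}.$
Both differ from $\Si$ and $T_\ep\Si'$ only over $\cO'\cap\{\chi>0\}.$
So by \eqref{generic} every intersection comes from the sheets of heights
\[-v_1+s\chi\quad\text{and}\quad-v_1+\ep+s_1\chi,\]
at a point where $\chi>0$ and $(s-s_1)d\chi=0.$
If $s=s_1$ there would be a chord from $\La$ to $\La'$ of length $-\ep.$
By Lemma \ref{product} (ii) it would give a point of $\Si\cap T_\ep\Si',$ contrary to \eqref{generic}.
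So $s\ne s_1$ and $v=0,$ and there is a chord from $\La$ to $\La'$ of length $s-s_1-\ep\in[-3\ep,a_0].$
This happens for finitely many $s,$ and not for $s=s_2.$
Nor does it happen for $s=0$ if $-2\ep-a_0$ is not the length of a chord, which we arrange when choosing $a_0.$
The other hypotheses hold as before.
So $\kappa'\circ f$ factors as
\[F\xrightarrow{\ \kappa\ }F_2\xrightarrow{\ f_1\ }F_1'\]
with $F_2$ a sheaf on $\Si_2:=\La\bt W^{0,s_2}.$
Altogether we have
\begin{equation}\label{factor}
g_1\circ f_1\circ\kappa=\tau:F\to T_{2\ep}F.
\end{equation}
\renewcommand{\qedsymbol}{}
\end{proof}

\begin{proof}[Step 3: the contradiction]
Let $0<c\le2\ep.$
By \eqref{displace} the model $T_cW$ is disjoint from $W.$
It is also disjoint from $W^{0,s_2},$ for a new intersection would have $v=0$ and $c=s_2,$ whereas $s_2>2\ep.$
Since $\La$ is admissible, Lemma \ref{product} (ii) shows that $T_c\Si$ is disjoint from $\Si$ and from $\Si_2.$
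So by Lemma \ref{translate}, composition with $\tau$ gives isomorphisms
\[\Hom(F_2,F)\cong\Hom(F_2,T_{2\ep}F),\qquad\Hom(F,F)\cong\Hom(F,T_{2\ep}F).\]
By the first, $g_1\circ f_1=\tau\circ\varrho$ for some $\varrho:F_2\to F.$
By \eqref{factor} and the second, $\varrho\circ\kappa$ is the identity of $F.$
Thus $F$ is a direct summand of $F_2,$ and comparing microsupports we get $\Si\subset\Si_2.$
Since $\La$ is admissible, this means $W\subset W^{0,s_2}.$
But the only point of $W$ over $(0,\ee)$ has $z=0,$ and that of $W^{0,s_2}$ has $z=s_2>0.$
This contradiction proves Theorem \ref{packing}.
\end{proof}

We say that an immersed Lagrangian $L\to X$ is {\it $\delta$-separated} if, for any two distinct points $x,x'\in L$ with the same image, the real lines $\det T_xL$ and $\det T_{x'}L$ make an angle greater than $\delta.$
Every embedded Lagrangian is $\delta$-separated.
Adding the result of \S\ref{s5} we obtain:

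\begin{cor}\label{final}
Under Hypothesis \ref{hyp} there is $C$ such that for every $V\ge1$ there are, up to reparametrization, at most $\exp(CV^2)$ closed connected $\delta$-separated Maslov-zero Lagrangians in $X_0$ of volume at most $V.$
In particular Theorems \ref{main} and \ref{Jmin} hold.
\end{cor}

\begin{proof}
Take $k$ such Lagrangians, no two of which differ by a reparametrization.
Their Gauss lifts are distinct admissible Legendrians with zero defect.
By Theorem \ref{perturb} we can perturb them to admissible Legendrians of volume at most $2V$ for which all ordered pairs of distinct members are transverse and positive.
Theorem \ref{packing} then gives $k\le\exp(4CV^2),$ with $C$ the constant of that theorem.

For Theorems \ref{main} and \ref{Jmin} we take $X_0=X,$ $\delta=1$ and $(\omega,\alpha)$ as in Example \ref{ex}.
The volumes in those theorems are comparable to the one used here, so only the constant changes.
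\end{proof}

\end{document}
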